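# Integrality of quantum representations and property F

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the braid group representations of every braided fusion category are defined over a ring of algebraic integers. The same holds for the mapping class group representations of every modular category, and all Reshetikhin–Turaev invariants of links and closed 3-manifolds are algebraic integers. We also prove that a braided fusion category is unitary if and only if its braid group images are relatively compact. Consequently, it has property F if and only if all its Galois conjugates are unitary. This proves the "only if" half of the Naidu–Rowell property F conjecture without extra hypotheses. We prove the whole conjecture for multiplicity-free categories.

## 1. Introduction

All fusion categories are over $\mathbb C$. A braided fusion category $\mathcal C$ has *property F* if the image of the braid group $B_n$ in $\operatorname{Aut}(X^{\otimes n})$ is finite for all $X$ and $n$. Naidu and Rowell [NR] conjectured that this happens exactly when $\mathcal C$ is *weakly integral*, that is, $\operatorname{FPdim}\mathcal C\in\mathbb Z$. Delaney, Galindo, Plavnik, Rowell and Zhang [DGPRZ] showed that zesting preserves property F. Here we determine which categories have it, by studying the representations at every place of their field of definition.

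### Previous results

*Property F.* Green and Nikshych [GN], extending [ERW], proved property F for weakly group-theoretical categories. Li and Ruan [LR1] proved the analogue for mapping class groups. Li and Ruan [LR2], and independently Asher et al. [ABCPT], proved that property F implies weak integrality under a hypothesis: $\mathcal C$ must have a pivotal structure that is positive on the intersection of its Müger center and its adjoint subcategory.

*Integrality.* To my knowledge, integrality of quantum invariants was known only for specific families.

- For quantum groups at roots of unity of prime order, see Murakami [Mu], Masbaum–Roberts [MR] and Lê [Le].
- At arbitrary roots of unity it was known for $SU(2)$ and $SO(3)$ (Beliakova–Chen–Lê [BCL]), and for all simple Lie algebras when the manifold is an integral homology sphere (Habiro–Lê [HL]).
- Integral structures on the mapping class group representations were obtained for quantum groups at prime order by Gilmer [Gi], Gilmer–Masbaum [GM] and Chen–Lê [CL].

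For general categories, Godfard [Go1, Go2] proved that the representations are semisimple and underlie variations of Hodge structure.

### New results

Call a representation *integral* if it is conjugate to one with entries in the ring of integers of a number field.

**Theorem A.** *Let $\mathcal C$ be a braided fusion category.*

1. *The representation of $B_n$ on $\operatorname{Hom}(b,X^{\otimes n})$ is integral for all objects $b,X$ and all $n$.*
2. *If $\mathcal C$ is ribbon, the invariant of every colored framed link in $S^3$ is an algebraic integer.*
3. *If $\mathcal C$ is modular, its representations of the centrally extended pure mapping class groups are integral, in every genus and for all colors.*
4. *If $\mathcal C$ is modular, the Reshetikhin–Turaev invariant $\tau(M,L)$, normalized by $\tau(S^3,\emptyset)=1$, is an algebraic integer for every closed connected oriented 3-manifold $M$ and colored framed link $L\subset M$.*

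Call $\mathcal C$ *bounded* if all its braid group images are relatively compact. Call it *unitary* if it is equivalent to a unitary fusion category.

**Theorem B.** *A braided fusion category is bounded if and only if it is unitary.*

**Theorem C.** *A braided fusion category has property F if and only if all its Galois conjugates are unitary. In particular, every braided fusion category with property F is weakly integral.*

**Theorem D.** *A pseudo-unitary braided fusion category with all fusion multiplicities at most $1$ is unitary. The property F conjecture holds for all multiplicity-free braided fusion categories.*

I do not prove that weak integrality implies property F in general. By Theorem C, that implication is equivalent to the statement that every weakly integral braided fusion category is unitary.

### Methods

Proving integrality through harmonic maps to buildings goes back to Gromov and Schoen [GS]. The idea of treating all the local systems of a category together by harmonic methods is Godfard's, at the archimedean place.

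The main new step is the vanishing argument of §3. An unbounded $p$-adic braid representation would produce a nonzero symmetric function. Under $N$-fold cabling this function is polynomial in $N$, yet it stays bounded because there are only finitely many simple objects. This is a higher-degree analogue of Vafa's argument that twists are roots of unity.

### Standard facts

Write $\mathrm{FP}$ for Frobenius–Perron dimension. In a ribbon category, write $d_a$ and $\theta_a$ for dimensions and twists, and $S_{ab}=\operatorname{tr}(c_{b,a}c_{a,b})$. We use the following facts; see [ENO, DGNO, EGNO].

- **(F1)** A braided or ribbon fusion category is defined over a number field. Its Galois conjugates $\mathcal C^\sigma$ have the same fusion rules, and $\dim\mathcal C^\sigma=\sigma(\dim\mathcal C)$.
- **(F2)** The sphericalization $\widetilde{\mathcal C}$ of a braided fusion category is ribbon, and has a faithful, essentially surjective braided functor to $\mathcal C$. Each simple $a$ has two simple lifts $\tilde a$, with opposite dimensions and opposite twists. Moreover $\dim\mathcal C=\sum_a d_{\tilde a}^2$.
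- **(F3)** In a ribbon fusion category, $\theta^r=1$ for some $r\geq1$. Dimensions of simple objects are nonzero real algebraic integers.
- **(F4)** A simple object $c$ is transparent, meaning that it lies in the Müger center, if and only if $S_{gc}=d_gd_c$ for all simple $g$. Otherwise $\sum_g d_gS_{gc}=0$.
- **(F5)** Unitary categories and weakly integral categories are pseudo-unitary, meaning $\dim\mathcal C=\mathrm{FP}(\mathcal C)$. A pseudo-unitary category has a spherical structure with $d=\mathrm{FP}$. Every braiding on a unitary fusion category is unitary [Ga].

## 2. Spectral forms of $p$-adic local systems

Let $k$ be a finite extension of $\mathbb Q_p$.

**Lemma 2.1.** *Let $\Gamma$ be a finitely generated group.*

*(a) A representation of $\Gamma$ over $k$ is bounded if it has a filtration with bounded subquotients.*

*(b) A representation of $\Gamma$ over a number field $K$ is integral if it is bounded at every finite place.*

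*Proof.* (a) Write the generators and their inverses in block triangular form with integral diagonal blocks. Conjugation by a suitable block scalar matrix makes the other blocks integral.

(b) At almost every place the generators preserve the standard lattice. Hence the span of $\Gamma\mathcal O_K^N$ is a $\Gamma$-stable lattice. It becomes free over a finite extension of $K$. ∎

Let $U$ be a smooth connected complex quasi-projective variety. Call a $k$-local system on $U$ *admissible* if its monodromy around each boundary component of a simple normal crossings compactification has finite order. Local monodromies at a boundary point commute. So it is equivalent to require finite monodromy at the punctures of every smooth curve mapping to $U$. Admissibility is preserved by pullback and can be tested on a dense open subset.

The next proposition packages known results.

**Proposition 2.2.** *An admissible local system $L$ of rank $N$ determines regular symmetric differentials $s_m(L)\in H^0(U,\operatorname{Sym}^m\Omega^1_U)$ for $m\ge1$. They depend only on the isomorphism class of $L$, and have the following properties.*

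- **(S1)** *At each point there are covectors $\eta_1,\dots,\eta_N$ with $s_m(L)=\sum_j\eta_j^m$ for all $m$.*
- **(S2)** *$s_m(L\oplus L')=s_m(L)+s_m(L')$.*
- **(S3)** *$s_m(g^*L)=g^*s_m(L)$ for every morphism $g$ of smooth quasi-projective varieties.*
- **(S4)** *If all $s_m(L)$ vanish, then $L$ has bounded monodromy.*

*Proof.* Suppose first that $U$ is projective and $L$ is semisimple. We use three facts.

1. There is an equivariant, locally Lipschitz, pluriharmonic map $u$ from the universal cover of $U$ to the space of norms on $k^N$, the extended building of $GL_N(k)$. Off a closed set of Hausdorff codimension at least two, $u$ locally takes values in an apartment $\mathbb R^N$, with pluriharmonic coordinates $u_j$ [GS, BBT].
2. The symmetric functions of the forms $\partial u_j$ extend to holomorphic symmetric differentials on $U$. Pullbacks of $u$ are pluriharmonic, and these differentials commute with pullback [Ey, BBT].
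3. Near almost every point, two such maps lie in a common apartment and differ by a translation [DM, Theorem B].

Set $s_m(L)=\sum_j(\partial u_j)^m$. By fact 3 this is independent of $u$. Property (S1) holds on a dense set, hence everywhere by continuity. A direct sum of pluriharmonic norms is pluriharmonic, which gives (S2). If all $s_m$ vanish, then $u$ is constant and the monodromy fixes a norm, which gives (S4). Pullback between smooth projective varieties preserves semisimplicity in characteristic zero [Si], so fact 2 gives (S3).

For arbitrary $L$ on projective $U$, put $s_m(L)=s_m(L^{ss})$. The four properties persist, using Lemma 2.1(a) for (S4).

For general $U$, Selberg's lemma gives a finite étale Galois cover $U'\to U$ on which the monodromy group is torsion-free. By admissibility, the pullback of $L$ extends to a smooth projective compactification of $U'$. By the projective case of (S3) and resolution of indeterminacy, the resulting forms are independent of the choices and Galois invariant. They descend to $U$ and satisfy (S1)–(S4). ∎

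## 3. Integrality of braid representations

We prove Theorem A(1). By (F2) we may assume that $\mathcal C$ is ribbon. Choose a model over a number field $K$, and let $k$ be the completion of $K$ at a finite place. By Lemma 2.1, it suffices to prove boundedness over $k$.

Fix an object $A$. For nonzero objects $X_1,\dots,X_n$ and a simple object $b$, the pure braid group acts on $\operatorname{Hom}(b,A\otimes X_1\otimes\dots\otimes X_n)$. This gives a $k$-local system $L_b(X_1,\dots,X_n)$ on the space of distinct points $(w,z_1,\dots,z_n)$ in $\mathbb C$. The point $w$ has color $A$.

These local systems are admissible. Indeed, along a punctured curve, the orders of the differences of the coordinates sort the points into nested or disjoint clusters. The local monodromy is a product of powers of the full twists on these clusters. The twists commute, and have finite order by (F3).

Fix $m\ge1$ and define

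$$F(X_1,\dots,X_n)=\frac{1}{\prod_i\mathrm{FP}(X_i)}\sum_b \mathrm{FP}(b)\; s_m\big(L_b(X_1,\dots,X_n)\big)(\partial_w).$$

The affine group of $\mathbb C$ is connected, so it preserves the isomorphism class of $L_b$. By (S3), $F$ therefore depends only on the variables

$$y_i=\frac1{z_i-w},$$

and is homogeneous of degree $m$ in them. It is a rational function, regular where the $y_i$ are nonzero and distinct.

**Lemma 3.1.** *The function $F(X_1,\dots,X_n;y)$ is a polynomial in $y$, with the following properties.*

*(a) It is invariant under simultaneous permutations of the $X_i$ and the $y_i$.*

*(b) It is a convex combination of the functions $F(a_1,\dots,a_n;y)$ with all $a_i$ simple.*

*(c) Setting $y_n=y_{n-1}$ gives $F(X_1,\dots,X_{n-2},X_{n-1}\otimes X_n;y_1,\dots,y_{n-1})$.*

*(d) Setting $y_n=0$ gives $F(X_1,\dots,X_{n-1};y_1,\dots,y_{n-1})$.*

*Proof.* The braiding identifies the permuted local systems, which gives (a). The local system is additive in each $X_i$, so (S2) gives (b).

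We first prove (c) and (d) as statements about limits. Fix $z_1,\dots,z_{n-1}$ and put $\Sigma=\mathbb C\setminus\{z_1,\dots,z_{n-1}\}$. With $r$ as in (F3), set $z_n=t(s)$, where

$$t(s)=z_{n-1}+s^r\ \text{ in case (c)},\qquad t(s)=s^{-r}\ \text{ in case (d)}.$$

Let $B$ be the affine line with the finitely many $s\neq0$ satisfying $t(s)\notin\Sigma$ removed. Put

$$T=\{(w,s)\in\Sigma\times B: w\ne t(s)\}.$$

This is a smooth surface containing $\Sigma\times\{0\}$.

Pull $L_b$ back to $T\setminus\{s=0\}$. Its monodromy around $s=0$ is the $\pm r$-th power of a double braiding, so it is trivial. The pullback therefore extends to an admissible local system $\overline L$ on $T$.

Consider a loop of $w$ in $\Sigma$, with $s$ small. In case (c) it treats $z_{n-1}$ and $z_n$ as a single cable. In case (d) it does not interact with $z_n$. So the restriction of $\overline L$ to $\Sigma\times\{0\}$ is, respectively,

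$$L_b(X_1,\dots,X_{n-1}\otimes X_n)|_\Sigma
\qquad\text{or}\qquad
\bigoplus_c L_c(X_1,\dots,X_{n-1})|_\Sigma^{\oplus N_{c,X_n}^b}.$$

The function $s_m(\overline L)(\partial_w)$ is regular on $T$. By (S3), its value at $s=0$ is computed from this restriction. Together with (S2) and the identity

$$\sum_bN_{c,X_n}^b\,\mathrm{FP}(b)=\mathrm{FP}(c)\,\mathrm{FP}(X_n),$$

this shows that $F$ has the limits asserted in (c) and (d).

These limits are finite. By (a), $F$ has no pole along any hyperplane $y_i=y_j$ or $y_i=0$. Hence it is a polynomial. ∎

**Proposition 3.2.** *$F(X,\dots,X;y)=0$ for every nonzero $X$ and every $n$.*

*Proof.* Write $F_n$ for this polynomial in $n$ variables. The $F_n$ are symmetric, homogeneous of degree $m$, and compatible with setting a variable equal to zero. They therefore define a single symmetric function. Thus there is a polynomial $\Phi$, independent of $n$ and with $\Phi(0)=0$, such that

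$$F_n(y)=\Phi\big(p_1(y),\dots,p_m(y)\big),\qquad p_j(y)=\sum_iy_i^j .$$

Fix $y\in\mathbb C^n$. Evaluate $F_{Nn}$ at the tuple in which each $y_i$ is repeated $N$ times. By (a) and (c),

$$\Phi\big(Np_1(y),\dots,Np_m(y)\big)=F(X^{\otimes N},\dots,X^{\otimes N};y).$$

By (b), the right side lies in the convex hull of the finitely many numbers $F(a_1,\dots,a_n;y)$. So it is bounded independently of $N$. The left side is a polynomial in $N$ with zero constant term, so it vanishes identically. Take $N=1$. ∎

*Proof of Theorem A(1).* Take $A=X_1=\dots=X_n=X$. At any point of the configuration space, let $\eta_{b,j}$ be the covectors of $L_b$ given by (S1). Proposition 3.2 says that

$$\sum_{b,j}\mathrm{FP}(b)\,\eta_{b,j}(\partial_w)^m=0\qquad\text{for all }m\ge1 .$$

The weights are positive. Grouping equal values and using a Vandermonde determinant gives $\eta_{b,j}(\partial_w)=0$ for all $b,j$.

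The local system $L_b$ is isomorphic to its pullback under any permutation of the $n+1$ points. So the covectors vanish on every coordinate vector, and all $s_m(L_b)$ are zero. By (S4), the pure braid group has bounded image. It has finite index, so $B_{n+1}$ has bounded image too. ∎

## 4. Links, mapping class groups and 3-manifolds

*Proof of Theorem A(2).* Changing a framing multiplies the invariant of a link with simple colors by a root of unity. So by additivity and Alexander's theorem, we may assume that the link is the closure of a colored braid $\beta$. Its invariant is

$$\sum_b d_b\operatorname{Tr}\big(\beta\mid\operatorname{Hom}(b,X_1\otimes\dots\otimes X_n)\big).$$

Part (1), applied to the direct sum of the distinct colors, shows that the eigenvalues of $\beta$ are algebraic integers. So are the $d_b$. ∎

Now let $\mathcal C$ be modular. Put $D=\sqrt{\dim\mathcal C}$ and $\kappa=D^{-1}\sum_ad_a^2\theta_a$. The number $\kappa$ is a root of unity. Enlarge $K$ to contain $D$ and $\kappa$.

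Let $\Sigma$ be a closed connected surface with colored framed marked points, and let $V$ be its state space. A colored framed link $L$ in $(\Sigma\setminus\text{marked points})\times[0,1]$ defines an operator $Z(L)$ on $V$. We use these standard properties of the TQFT [Tu, BK].

- Stacking links multiplies their operators. The operator of a mapping class $\varphi$ conjugates $Z(L)$ to $Z(\varphi L)$.
- Up to a power of $\kappa$, the trace of the operator of a mapping cylinder containing a link is the invariant of the corresponding mapping torus. Here the invariant of $S^3$ is $D^{-1}$.
- A simple closed curve $\gamma$ decomposes $V$ into summands indexed by simple objects $c$. The curve $\gamma$ colored by $a$ acts on these summands by $S_{ac}/d_c$. The Dehn twist has a lift $t_\gamma$ acting by $\theta_c^{\pm1}$.

Let $\Gamma\subset GL(V)$ be generated by $\kappa$ and the $t_\gamma$. This group is finitely generated, and it contains the image of the centrally extended pure mapping class group.

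**Proposition 4.1.** *The group $\Gamma$ is bounded at every finite place. For all $g\in\Gamma$ and all $L$, the eigenvalues of $gZ(L)$ are algebraic integers.*

*Proof.* Fix a surgery presentation of $\Sigma\times S^1$ with $e$ components. The surgery formula and Theorem A(2) show that $D^{e+1}\operatorname{Tr}Z(L)$ is an algebraic integer for every $L$. The exponent does not depend on $L$.

Work over a finite extension $k$ of a completion of $K$. Let $\Lambda$ be the $\mathcal O_k$-span of the $Z(L)$, and let $\mathcal A=k\Lambda$. Then $\Lambda$ is a ring on which the trace is bounded. Choose $k$ so that the composition factors of the $\mathcal A$-module $V$ are absolutely simple.

The form $\operatorname{Tr}_V(xy)$ is nondegenerate on $\mathcal A/\operatorname{rad}\mathcal A$. Pairing with a basis chosen from $\Lambda$ shows that $\Lambda$ has bounded image in this quotient. Hence, for every composition factor $W$, the image $\Lambda_W$ of $\Lambda$ is a lattice in $\operatorname{End}(W)$.

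Since the matrix $S$ is invertible, each $t_\gamma$ is a linear combination of the operators of the colored curve $\gamma$. So $\Gamma\subset\mathcal A^\times$, and $\Gamma$ acts on $W$. It normalizes $\Lambda_W$, so $\|g\|\,\|g^{-1}\|$ is bounded on $\Gamma$, where we use the maximum norm in a basis of $W$.

The group $\Gamma$ is generated by elements of finite order, so $|\det_Wg|=1$. Thus $\|g^{-1}\|\ge1$, and $\Gamma$ is bounded on $W$. By Lemma 2.1(a) it is bounded on $V$.

Finally, $\Gamma\Lambda_W$ is bounded and closed under multiplication. Its elements therefore have eigenvalues of absolute value at most $1$. This holds at every finite place. ∎

*Proof of Theorem A(3) and A(4).* Part (3) follows from Proposition 4.1 and Lemma 2.1(b).

For (4), choose an open book decomposition of $M$ with connected binding [My]. The complement of a thickened page is a handlebody, so $L$ can be isotoped into the thickened page.

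Cap off the page by a disc with one marked point, obtaining a closed surface $\Sigma$. Then $M$ arises from the mapping torus of the monodromy on $\Sigma$ by surgery along the circle swept out by that point. The surgery and trace formulas give

$$\tau(M,L)=\sum_a d_a\operatorname{Tr}\big(g_aZ(L)\mid V(\Sigma,a)\big).$$

Here $g_a$ is a lift of the monodromy to the group $\Gamma$ for the color $a$, with powers of $\kappa$ absorbed. The factor $D^{-1}$ from the surgery cancels the factor $D$ from the normalization of $\tau$. Every summand is an algebraic integer by Proposition 4.1. ∎

## 5. Bounded categories are unitary

A unitary braided category is bounded by (F5). We prove the converse.

### 5.1. Reduction

Let $\mathcal C$ be bounded, and let $\operatorname{Rep}H$ be the maximal Tannakian subcategory of its Müger center. The de-equivariantization $\mathcal B=\mathcal C_H$ is braided, with Müger center $\mathrm{Vec}$ or $\mathrm{sVec}$. There is a dominant braided functor $\mathcal C\to\mathcal B$, and $\mathcal C\simeq\mathcal B^H$ [DGNO]. Dominance implies that $\mathcal B$ is bounded.

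Reutter [Re] proved that forgetting unitary structures is an equivalence from the 2-groupoid of unitary fusion categories to that of unitarizable ones. So if $\mathcal B$ is unitary, the $H$-action can be made unitary. Equivariant structures on objects can then be made unitary by averaging, so $\mathcal B^H$ is unitary.

It therefore suffices to treat $\mathcal B$.

### 5.2. Approximating projections by braids

In this subsection, $\mathcal D$ is a bounded ribbon fusion category satisfying the following condition.

> (∗) The transparent simple objects with trivial twist are $\mathbf 1$ and possibly one invertible object $f$, with $d_f=-1$ and $c_{f,f}=-1$.

By (F2), the sphericalization $\widetilde{\mathcal B}$ satisfies (∗).

Call a sum of copies of $\mathbf 1$ and $f$ *inert*. Let $e_U\in\operatorname{End}(U)$ be the central idempotent onto the inert part of $U$. For simple $a$, the inert part of $a\otimes a^*$ is $\mathbf 1$, because $f\otimes a\cong a$ would force $d_a=0$.

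By (F4), a sum $G$ of all the simple objects with generic positive multiplicities satisfies

$$S_{Gc}/d_c\ne d_G\qquad\text{for every non-transparent simple }c. \tag{1}$$

Fix such a $G$. For a morphism $x$, put $\operatorname{rk}x=\mathrm{FP}(\operatorname{Im}x)$.

Let $W$ be a word in simple objects, identified with its tensor product. Let $A_n(W)\subset\operatorname{End}(W\otimes G^{\otimes n})$ be the span of the color-preserving framed braids. These braids form a relatively compact group, so we can choose invariant inner products on the multiplicity spaces. Then $A_n(W)$ is a $*$-algebra of operators, with $\beta^*=\beta^{-1}$ for braids. In particular,

$$\operatorname{rk}x^*=\operatorname{rk}x,\qquad \operatorname{rk}(x^*x+y^*y)\ge\operatorname{rk}x .$$

Let $\mathcal R(W)$ be the quotient of $\prod_n\operatorname{End}(W\otimes G^{\otimes n})$ by the ideal of sequences with $\operatorname{rk}x_n=o(\mathrm{FP}(G)^n)$. The map $x\mapsto(x\otimes\mathrm{id})_n$ embeds $\operatorname{End}(W)$ in $\mathcal R(W)$.

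Let $\mathcal A(W)$ be the image of $\prod_nA_n(W)$ in $\mathcal R(W)$. It is a $*$-algebra in which

$$x^*x+y^*y=0\ \Longrightarrow\ x=0. \tag{2}$$

Conjugating $W$ by a braid induces a $*$-isomorphism between these algebras. Adding strands on the left induces a $*$-homomorphism. Combining the two, we may add strands anywhere.

**Lemma 5.1.** *If $U$ is a block of consecutive strands of $W$, then $e_U$, tensored with identities, is a self-adjoint element of $\mathcal A(W)$.*

*Proof.* We may assume $W=U$. Let $M_j$ be the pure braid in which the $j$-th copy of $G$ passes over the earlier copies, encircles $U$, and returns the same way.

Average over the closure of the group generated by $\theta_U,M_1,\dots,M_n$. This gives a self-adjoint idempotent $E_n\in A_n(U)$, whose image is the fixed subobject.

The generators are natural in $U$, so we can examine each simple summand $c$ of $U$ separately. If $c$ is inert, they act trivially on $c\otimes G^{\otimes n}$. If $c$ is transparent but not inert, then $\theta_c\neq1$ and nothing is fixed.

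Suppose $c$ is not transparent. Let $\iota:I_n\hookrightarrow c\otimes G^{\otimes n}$ be the subobject fixed by $M_1,\dots,M_n$. Then $I_{n+1}$ is the kernel of

$$x=(M_{n+1}-1)(\iota\otimes\mathrm{id}_G).$$

The partial trace of $x$ over the last $G$ is $(S_{Gc}/d_c-d_G)\,\iota$, which is injective by (1). This partial trace factors through $\operatorname{Im}(x)\otimes G^*$. Therefore $\operatorname{rk}x\ge\mathrm{FP}(I_n)/\mathrm{FP}(G)$, and

$$\frac{\mathrm{FP}(I_{n+1})}{\mathrm{FP}(G)^{n+1}}\le\Big(1-\frac1{\mathrm{FP}(G)^2}\Big)\frac{\mathrm{FP}(I_n)}{\mathrm{FP}(G)^n}.$$

Hence $\operatorname{rk}(E_n-e_U\otimes\mathrm{id})=o(\mathrm{FP}(G)^n)$. ∎

**Lemma 5.2.** *If a nonzero idempotent $e\in\operatorname{End}(W)$ is a self-adjoint element of $\mathcal A(W)$, then $\operatorname{tr}(e)/d_W>0$.*

*Proof.* Write $W=a_1\cdots a_l$, and let $Q=d_W^{-1}\,\mathrm{coev}\circ\mathrm{ev}\in\operatorname{End}(W\otimes W^*)$. This is the product of the commuting idempotents $e_U$ for the nested blocks $U=a_j\cdots a_la_l^*\cdots a_j^*$. So $Q$ is self-adjoint by Lemma 5.1.

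The element $y=(e\otimes\mathrm{id})Q$ is nonzero by duality. It satisfies $y^*y=\lambda Q$, where $\lambda=\operatorname{tr}(e)/d_W$. Thus $\lambda$ is real, and $\lambda\le0$ would contradict (2). ∎

**Proposition 5.3.** *The category $\mathcal B$ is pseudo-unitary.*

*Proof.* Work in $\widetilde{\mathcal B}$. Let $a,b,c$ be simple with $c\subset a\otimes b$, and put $U=a\otimes b\otimes c^*$. The inert part of $U$ is $U_0=\mathbf 1^{\oplus m}\oplus f^{\oplus l}$, with $m\ge1$.

The cabled braid group acts on $U_0^{\otimes N}$ through the symmetric group, as on the tensor power of a superspace of dimension $(m|l)$. By Lemma 5.1, the symmetrizer and antisymmetrizer of $U_0^{\otimes N}$ are self-adjoint idempotents in $\mathcal A(U^{\otimes N})$. Their traces are

$$\binom{m-l+N-1}{N}\qquad\text{and}\qquad\binom{m-l}{N}.$$

If $l\ge1$, both idempotents are nonzero for every $N$. But one of the two traces vanishes when $N>|m-l|$, contradicting Lemma 5.2. Hence $l=0$.

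Lemma 5.2 applied to $e_U$ now gives $d_ad_bd_c>0$. So all summands of $a\otimes b$ have dimensions of the same sign, and $a\mapsto|d_a|$ is a positive character of the fusion ring. It therefore equals $\mathrm{FP}$. By (F2), $\dim\mathcal B=\mathrm{FP}(\mathcal B)$. ∎

### 5.3. The adjoint on tangles

Give $\mathcal B$ the ribbon structure with positive dimensions. A transparent fermion then has twist $-1$. So $\mathcal B$ itself satisfies (∗), and its inert objects are the multiples of $\mathbf 1$.

Consider oriented ribbon tangles colored by simple objects, without coupons. Let $T^\dagger$ be the reflection of $T$ in a horizontal plane, with orientations reversed. This operation inverts braids and exchanges cups with caps.

**Lemma 5.4.** *If $x=\sum_ic_iT_i$ as a morphism in $\mathcal B$, then $x^\dagger=\sum_i\bar c_iT_i^\dagger$ depends only on $x$. If $x\ne0$, then $\operatorname{tr}(x^\dagger x)>0$.*

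*Proof.* By bending strands, assume that the $T_i$ go from the empty word to $W$. Put each $T_i$ in bridge position: a row of cups, then a framed braid, then caps to the right of $W$.

Adding a split unknot multiplies a tangle by a positive number. So we may arrange that the number of cups of each color is independent of $i$, and then the same holds for caps. Absorbing reorderings into the braids, we get

$$T_i=\lambda_i\,j'^{\,\dagger}\beta_i\,j,\qquad\lambda_i>0 .$$

Here the $\beta_i$ are framed braids on one word $W''$. The map $j:\mathbf 1\to W''$ consists of cups followed by a fixed braid, and $j':W\to W''$ adds cups. We rescale both by positive numbers so that $j^\dagger j=1$ and $j'^{\,\dagger}j'=\mathrm{id}$.

By Lemma 5.1, $Q=jj^\dagger$ and $Q'=j'j'^{\,\dagger}$ are self-adjoint in $\mathcal A(W'')$. Thus

$$y=j'xj^\dagger=Q'\Big(\sum_ic_i\lambda_i\beta_i\Big)Q$$

lies in $\mathcal A(W'')$, and $y^*=jx^\dagger j'^{\,\dagger}$. So $x=0$ implies $x^\dagger=0$. Also $y^*y=(x^\dagger x)\,Q$, so (2) shows that the scalar $x^\dagger x$ is positive when $x\ne0$. ∎

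Let $\mathcal T$ be the category spanned by tangles in $\mathcal B$, completed under direct sums and orthogonal projections. By Lemma 5.4 it is a rigid $C^*$-tensor category with simple unit and unitary braiding. The evident braided functor $\mathsf F:\mathcal T\to\mathcal B$ is faithful and essentially surjective.

### 5.4. Extending the adjoint to $\mathcal B$

This step follows the pattern of Müger's crossed product construction [Mü1].

For $Y\in\mathcal T$, consider the loop around $Y$ colored by $(\dim\mathcal B)^{-1}\sum_gd_g\,g$. By (F4) it projects onto the transparent part of $\mathsf FY$. Multiplying by a polynomial in $\theta_Y$ gives $e_{\mathsf FY}$. So this idempotent lies in $\operatorname{End}_{\mathcal T}(Y)$. It is central there, hence self-adjoint. Let $Y_0$ be its image.

The objects with $Y=Y_0$ form a symmetric rigid $C^*$-tensor category $\mathcal T_0$. It has the symmetric fiber functor $\omega=\operatorname{Hom}_{\mathcal B}(\mathbf 1,\mathsf F-)$.

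By the Doplicher–Roberts theorem, $\mathcal T_0$ is the category of unitary representations of a compact group. Any two symmetric fiber functors on it are isomorphic [DR, Mü2]. So we can choose inner products making $\omega$ a unitary tensor functor. Then

$$\mathsf H(Y)=\operatorname{Hom}_{\mathcal B}(\mathbf 1,\mathsf FY)=\omega(Y_0)$$

is a Hilbert space for every $Y\in\mathcal T$, and $\mathsf H(x^\dagger)=\mathsf H(x)^*$.

Every morphism $\varphi:\mathsf FY\to\mathsf FY'$ has a presentation

$$\varphi=\mathsf F(x)(\mathrm{id}\otimes\xi),\qquad Z\in\mathcal T_0,\quad \xi\in\omega(Z),\quad x:Y\otimes Z\to Y' .$$

For example, one can take $Z=(Y^*\otimes Y')_0$. Define

$$\varphi^\dagger=(\mathrm{id}\otimes\xi^*)\,\mathsf F(x^\dagger).$$

Let $\psi=\mathsf F(y)(\mathrm{id}\otimes\eta)$ be another morphism $\mathsf FY\to\mathsf FY'$. Use a hat for the result of bending the strand $Y$, so that $\hat\varphi=\mathsf H(\hat x)\xi\in\mathsf H(Y^*\otimes Y')$. Then

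$$\operatorname{tr}(\varphi^\dagger\psi)=\langle\xi,\mathsf H(\hat x^\dagger\hat y)\eta\rangle=\langle\hat\varphi,\hat\psi\rangle .$$

The trace pairing is nondegenerate. So $\varphi^\dagger$ is independent of the presentation and antilinear in $\varphi$, and $\operatorname{tr}(\varphi^\dagger\varphi)>0$ for $\varphi\neq0$.

Presentations can be composed and tensored, using the unitary braiding to move $Z$ to the right. Since $(\xi\otimes\eta)^*=\xi^*\otimes\eta^*$, the operation $\dagger$ reverses composition and respects tensor products.

It agrees with the adjoint on $\mathcal T$, and with the Hilbert space adjoint on morphisms between objects of $\mathsf F(\mathcal T_0)$. These morphisms generate all the others, so $\dagger$ is an involution.

Thus $\mathcal B$ is unitary, and Theorem B is proved. ∎

## 6. Property F

*Proof of Theorem C.* If $\mathcal C$ has property F, so does every $\mathcal C^\sigma$. Each conjugate is then unitary by Theorem B.

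Conversely, suppose that all conjugates are unitary. By Theorem A, each braid representation may be written over some $\mathcal O_K$. By (F5), its matrix entries are bounded under every embedding $K\to\mathbb C$. Only finitely many elements of $\mathcal O_K$ satisfy such bounds, so the image is finite.

Finally, under these conditions $\sigma(\dim\mathcal C)=\dim\mathcal C^\sigma=\mathrm{FP}(\mathcal C)$ for every $\sigma$. As in [LR2, ABCPT], it follows that the algebraic integer $\mathrm{FP}(\mathcal C)$ is rational, hence lies in $\mathbb Z$. ∎

**Corollary 6.1.** *Property F depends only on the underlying fusion category. If $\mathcal C$ has property F, so does its Drinfeld center.*

*Proof.* The criterion in Theorem C does not involve the braiding. Taking centers commutes with Galois conjugation and preserves unitarity [Ga]. ∎

Weakly group-theoretical categories are unitary [GHR], and they form a Galois-stable class. So Theorem C also contains the theorem of Green and Nikshych.

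## 7. Multiplicity-free categories

Let $\mathcal C$ be pseudo-unitary, braided and multiplicity-free. Embed it in its center $\mathcal M$, which is modular with positive dimensions. The spaces

$$V(a_1,\dots,a_n)=\operatorname{Hom}_{\mathcal M}(\mathbf 1,a_1\otimes\dots\otimes a_n)$$

form local systems on compact moduli stacks of twisted genus zero curves.

We use Godfard's theorem [Go1]. These local systems carry polarizable complex variations of Hodge structure, compatible with the gluing, vacuum and permutation isomorphisms. Such a system of variations is unique up to shifting the degrees on $V(a_1,\dots,a_n)$ by $\sum_i\delta(a_i)$, for a function $\delta$ on simple objects.

In particular, each local system preserves a nondegenerate Hermitian form. So for every colored framed pure braid $\beta$,

$$\operatorname{tr}(\beta^{-1})=\overline{\operatorname{tr}(\beta)}. \tag{3}$$

**Lemma 7.1.** *For simple $a,b\in\mathcal C$, the monodromy of $V=V(a,b,b^*,a^*)$ is unitary.*

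*Proof.* Put $W=a\otimes b\otimes b^*\otimes a^*$. Consider tangles obtained from framed pure braids on $W$ and auxiliary strands by closing the auxiliary strands. Their formal span is closed under products and under $\dagger$. By (3), $\operatorname{tr}(x^\dagger)=\overline{\operatorname{tr}x}$ on this span.

By modularity, the projection of any block of strands onto its $c$-isotypic part is a combination of loops around that block. Applying $\dagger$ gives the same projection, because $\overline{S_{gc}}=S_{g^*c}$.

Cut down by the projection onto the $\mathbf 1$-isotypic part of $W$. We obtain a subalgebra of $\operatorname{End}(V)$ containing two kinds of projections:

- the projections $P_c$ onto the channels $c\subset a\otimes b$, which have rank one since $\mathcal C$ is multiplicity-free;
- the rank one projection $Q$ onto the unit channel of $b\otimes b^*$.

A partial trace gives

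$$QP_cQ=\frac{d_c}{d_ad_b}\,Q .$$

So if $v$ spans the image of $Q$, the vectors $P_cv$ form a basis of $V$. Hence the subalgebra is all of $\operatorname{End}(V)$.

If a formal combination $x$ acts by zero, then $\operatorname{tr}(x^\dagger y)=\overline{\operatorname{tr}(y^\dagger x)}=0$ for all $y$. Thus $x^\dagger$ also acts by zero. So $\dagger$ is an antilinear anti-involution of $\operatorname{End}(V)$, and is the adjoint for a nondegenerate Hermitian form $h$.

Pure braids preserve $h$. The basis $P_cv$ is orthogonal, and

$$h(P_cv,P_cv)=\frac{d_c}{d_ad_b}\,h(v,v).$$

All dimensions are positive, so $h$ is definite. ∎

*Proof of Theorem D.* Take the Hodge structures to have weight zero, so that only the first Hodge degree matters. Shift them so that every $V(a,a^*)$ has degree $0$. For simple $a,b,c\in\mathcal C$, a nonzero $V(a,b,c)$ is a line. Call its degree $p(a,b,c)$.

A variation with unitary monodromy on a compact base has flat Hodge decomposition [Si]. Apply this to the local system of Lemma 7.1.

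At the boundary point where $b$ and $b^*$ collide, gluing shows that $v$ has degree $0$. At the boundary point where $a$ and $b$ collide, the channel $c^*\subset a\otimes b$ has degree $p(a,b,c)+p(a^*,b^*,c^*)$. The vector $v$ has a nonzero component in every channel. Hence

$$p(a,b,c)+p(a^*,b^*,c^*)=0. \tag{4}$$

Orientation reversal dualizes a modular functor [Tu, BK]. That is, $V(a_1,\dots,a_n)$ is the pullback of the dual of $V(a_1^*,\dots,a_n^*)$ under complex conjugation of the moduli space, compatibly with the structure isomorphisms.

Dualizing negates Hodge degrees, and so does conjugating the base. We therefore obtain a second system of Hodge structures, in which $V(a,b,c)$ has degree $p(a^*,b^*,c^*)$ and $V(a,a^*)$ still has degree $0$. By uniqueness,

$$p(a^*,b^*,c^*)=p(a,b,c)+\delta(a)+\delta(b)+\delta(c),\qquad \delta(a^*)=-\delta(a).$$

Together with (4), this gives $p(a,b,c)=-\tfrac12\big(\delta(a)+\delta(b)+\delta(c)\big)$.

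By gluing, every $V(a_1,\dots,a_n)$ with $a_i\in\mathcal C$ is concentrated in the single degree $-\tfrac12\sum_i\delta(a_i)$. Its polarization is therefore definite. So $\mathcal C$ is bounded, and it is unitary by Theorem B.

If $\mathcal C$ is weakly integral and multiplicity-free, so are all its Galois conjugates. They are pseudo-unitary by (F5), hence unitary. Theorem C now gives property F. The converse implication is part of Theorem C. ∎
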